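\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[left=3.2cm,right=3.2cm,bottom=3.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)},ref=\alph*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hf}{\widehat{f}}
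\newcommand{\hI}{\widehat{I}}
\newcommand{\hnu}{\widehat{\nu}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Specification and Large Deviations for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{37D35, 37D25, 37E30, 37B45, 60F10}

\begin{abstract}
We prove a global large deviation principle for the ergodic measures of maximal entropy of an arbitrary $C^\infty$ surface diffeomorphism with positive entropy. The main step is a two-dimensional version of Blokh's specification theorem. To each infinite homoclinic class we associate a partition of the surface into continua, which are single points almost everywhere for every ergodic measure of positive entropy on the class. Once these continua are collapsed, the diffeomorphism has the weak specification property, and it has specification if it is topologically mixing. On this factor the full level-2 large deviation principle holds, with the entropy defect as rate function. On the surface itself the upper bound always holds, and the lower bound holds at every measure on the class without ergodic components of zero entropy. An example shows that, without collapsing, there may be no large deviation principle at all.
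\end{abstract}

\maketitle

\section{Introduction}

Large deviation theory measures how unlikely it is for a long orbit segment to have the wrong statistics. Let $T$ be a homeomorphism of a compact metric space $X$, and let $\cP(X)$ be the space of Borel probability measures with the weak$^*$ topology. The statistics of an orbit segment are recorded by the empirical measure $\cE_n(z)=\frac1n\sum_{i=0}^{n-1}\delta_{T^iz}$. A measure $\mu$ satisfies the \emph{level-2 large deviation principle} with lower semicontinuous rate function $I:\cP(X)\to[0,\infty]$ if
\[
\limsup_{n\to\infty}\frac1n\log\mu(\cE_n\in\cF)\le-\inf_{\cF}I
\quad\text{and}\quad
\liminf_{n\to\infty}\frac1n\log\mu(\cE_n\in\cU)\ge-\inf_{\cU}I
\]
for all closed sets $\cF$ and all open sets $\cU$. Such a principle describes deviations of every size for all continuous observables at once.

For uniformly hyperbolic systems the theory goes back to Orey and Pelikan \cite{op}, Kifer \cite{k} and Young \cite{y}. The rate function for the measure of maximal entropy is then the entropy defect $h_{\rm top}-h_\nu$, and the mechanism behind the lower bound is Bowen's specification property \cite{bo,ekw}. On the interval this mechanism does not need hyperbolicity: Blokh \cite{bl,bu1} proved that every topologically mixing interval map has specification. Chung, Rivera-Letelier and Takahasi \cite{crt} obtained the level-2 principle for Lebesgue measure and every topologically exact smooth interval map with non-flat critical points.

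In higher dimension, general results rely on codings by countable Markov shifts. These were constructed by Sarig \cite{sa} for surface diffeomorphisms; see \cite{bcl} for three-dimensional flows. Buzzi, Crovisier and Sarig proved that a $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal entropy \cite{bcs1}, and that these have strongly positive recurrent (SPR) codings \cite{bcs2}. They deduced a large deviation principle for \emph{small} deviations of H\"older observables. On the symbolic side, Takahasi \cite{ta} proved a level-2 principle for Gibbs measures, and Iommi, Riquelme and Velozo \cite{irv} proved level-2 upper bounds. With smooth systems as a motivation, Iommi, Jordan and Velozo \cite{ijv} recently treated deviations of arbitrary size for general mixing countable Markov shifts and their suspension flows.

Two obstacles separate the theorem of \cite{ijv} from a theorem about smooth systems. First, it concerns orbit segments that begin and end in a fixed finite union of cylinders. This restriction is removed there under combinatorial assumptions which never hold for a locally compact shift on an infinite alphabet. Second, a coding sees only some of the invariant measures. A deviation may be caused by an orbit that follows a non-hyperbolic measure, and the symbolic model does not tell us whether such an orbit can be reached, or left, in a short time.

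In this article we address both obstacles for surface diffeomorphisms, with no hyperbolicity assumption. The first is overcome by combining strong positive recurrence with the vanishing of the tail entropy. The second is a question of plane topology, and our answer is an analogue of Blokh's theorem.

Let $f$ be a $C^\infty$ diffeomorphism of a closed connected surface $M$, and let $H$ be the homoclinic class of a hyperbolic periodic orbit $\cO$. We assume that $H$ is infinite. Then $h:=h_{\rm top}(f|_H)$ is positive and $f|_H$ has a unique measure of maximal entropy $\mu$. If $h_{\rm top}(f)>0$, every ergodic measure of maximal entropy of $f$ arises in this way \cite{bcs1}. We write $\M_f(H)$ for the set of invariant probability measures on $H$. A \emph{continuum} is a non-empty compact connected set. The other notions used below are recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:spec}
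Let $H$ be an infinite homoclinic class of a $C^\infty$ surface diffeomorphism $f:M\to M$. There exist a homeomorphism $\hf$ of a compact metric space $\hM$ and a continuous surjection $\pi:M\to\hM$, whose fibres are continua, such that $\pi\circ f=\hf\circ\pi$ and the following hold.
\begin{enumerate}
\item The map $\hf$ has the weak specification property. If $f$ is topologically mixing, then $\hf$ has the specification property.
\item We have $\pi(H)=\hM$. Every ergodic measure in $\M_f(H)$ with positive entropy is carried by
\[
M_0=\{z\in M:\pi^{-1}(\pi z)=\{z\}\}.
\]
In particular, $h_{\pi_*\nu}(\hf)=h_\nu(f)$ for every $\nu\in\M_f(H)$.
\item If $f$ is topologically transitive, then a continuum is contained in a fibre of $\pi$ if and only if it has zero entropy for both $f$ and $f^{-1}$.
\end{enumerate}
\end{theorem}

Define rate functions on $\cP(M)$ and $\cP(\hM)$ by
\[
I(\nu)=\begin{cases}h-h_\nu(f)&\text{if }\nu\in\M_f(H),\\ \infty&\text{otherwise,}\end{cases}
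\qquad
\hI(\hnu)=\begin{cases}h-h_{\hnu}(\hf)&\text{if $\hnu$ is $\hf$-invariant},\\ \infty&\text{otherwise.}\end{cases}
\]
Let $\cG$ be the set of measures in $\M_f(H)$ for which almost every ergodic component is either homoclinically related to $\cO$ or carried by $M_0$. It contains every measure in $\M_f(H)$ whose ergodic components have positive entropy. Our main result is the following.

\begin{theorem}\label{thm:ldp}
Let $H$ be an infinite homoclinic class of a $C^\infty$ surface diffeomorphism $f$, and let $\mu$ be its measure of maximal entropy.
\begin{enumerate}
\item The measure $\pi_*\mu$ satisfies the level-2 large deviation principle for $\hf$, with rate function $\hI$.
\item For every closed set $\cF\subset\cP(M)$,
\[
\limsup_{n\to\infty}\frac1n\log\mu(\cE_n\in\cF)\le-\inf_{\cF}I .
\]
\item For every open set $\cU\subset\cP(M)$,
\[
\liminf_{n\to\infty}\frac1n\log\mu(\cE_n\in\cU)\ge-\inf_{\cU\cap\cG}I .
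\]
\end{enumerate}
\end{theorem}

For a single observable we obtain the formula of \cite[Theorem 1.1(a)]{ijv}, now on the surface and with no recurrence condition. Given a continuous function $\varphi:M\to\R$, let $S_n\varphi$ be its Birkhoff sums, let $P(\varphi)$ be its topological pressure on $H$, and let $\beta(\varphi)=\max_{\nu\in\M_f(H)}\int\varphi\dd\nu$. For $\gamma<\beta(\varphi)$ set
\begin{equation}\label{eq:J}
J^\varphi(\gamma)=\min_{q\ge0}\big(P(q\varphi)-q\gamma\big)-h .
\end{equation}

\begin{corollary}\label{cor:level1}
Let $\varphi:M\to\R$ be continuous and let $\gamma<\beta(\varphi)$. Assume that one of the following holds:
\begin{enumerate}
\item $\varphi$ is constant on the fibres of $\pi$;
\item $P(q\varphi)>q\beta(\varphi)$ for every $q$ at which the minimum in \eqref{eq:J} is attained.
\end{enumerate}
Then
\[
\lim_{n\to\infty}\frac1n\log\mu\big(S_n\varphi>n\gamma\big)=J^\varphi(\gamma).
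\]
\end{corollary}

Thus the formula holds for every $\gamma<\beta(\varphi)$, unless $\varphi$ has a freezing phase transition in the sense that $P(q\varphi)=q\beta(\varphi)$ for some $q$. The restrictions in Theorem~\ref{thm:ldp} and Corollary~\ref{cor:level1} cannot be dropped, even if one allows a different rate function.

\begin{theorem}\label{thm:failure}
There exist a $C^\infty$ diffeomorphism of a closed surface, with positive entropy and a unique measure of maximal entropy $\mu$, and a $C^\infty$ function $\varphi$, such that the distributions of $\frac1nS_n\varphi$ under $\mu$ satisfy no large deviation principle.
\end{theorem}

Several ideas in the proofs have earlier sources. De Carvalho and Paternain \cite{cp} showed that the continua of zero entropy of a $C^{1+\alpha}$ surface diffeomorphism can be collapsed. Our factor is a version of theirs attached to a single homoclinic class, and by Theorem~\ref{thm:spec}(c) the two agree in the transitive case. What is new is that the factor has specification. The device of trimming an arc so that it follows an orbit, and then letting it grow again, comes from the proof of Blokh's theorem \cite{bl,bu1}. We take from \cite{bcs1} the use of small quadrilaterals and a Sard theorem for laminations. The passage from pressure estimates to upper bounds follows \cite{k}, and the passage from entropy density to lower bounds follows \cite{ekw,ps}. We do not treat flows, or equilibrium states of non-constant potentials. \\

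{\bf Organization of the article.} Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:factor} we construct the factor and prove that it has specification. In Section~\ref{sec:measures} we compare its invariant measures with those of $f$, complete the proof of Theorem~\ref{thm:spec}, and deduce an entropy density result. Section~\ref{sec:rate} records the properties of the rate functions. Theorem~\ref{thm:ldp} and Corollary~\ref{cor:level1} are proved in Section~\ref{sec:ldp}. Section~\ref{sec:ex} contains two applications and the example of Theorem~\ref{thm:failure}.

\section{Surface diffeomorphisms and countable Markov shifts}\label{sec:prelim}

In this section we fix notation and state the known results on entropy, homoclinic classes and codings that will be used.

\subsection{Entropy and specification}
Let $T$ be a homeomorphism of a compact metric space $(X,d)$. For $0\le n\le\infty$ set
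\[
B_n(z,\epsilon)=\{w\in X:d(T^iz,T^iw)\le\epsilon\text{ for }0\le i<n\}.
\]
The entropy $h(T,Y)$ of a compact set $Y$, not necessarily invariant, is defined by counting $(n,\epsilon)$-separated subsets of $Y$ (see \cite[Chapter 7]{w}). Let $h^*(\epsilon)=\sup_zh(T,B_\infty(z,\epsilon))$.

\begin{theorem}[Buzzi \cite{bu2}, Newhouse \cite{ne}]\label{thm:tail}
For a $C^\infty$ diffeomorphism of a closed manifold, $h^*(\epsilon)\to0$ as $\epsilon\to0$, and the entropy is upper semicontinuous on the set of invariant probability measures.
\end{theorem}

\begin{definition}
Let $(z_i,n_i)_{i\ge1}$ be a sequence in $X\times\Z_{\ge0}$. A point $w$ \emph{$\epsilon$-shadows} this sequence \emph{with gaps} $(s_i)_{i\ge1}$ if
\[
d(T^{t_i+j}w,T^jz_i)\le\epsilon\quad\text{for all }i\ge1\text{ and }0\le j\le n_i,
\]
where $t_1=0$ and $t_{i+1}=t_i+n_i+s_i$. The map $T$ has the \emph{weak specification property} if for every $\epsilon>0$ there is $N$ such that every sequence is $\epsilon$-shadowed with some gaps $1\le s_i\le N$. It has the \emph{specification property} if for every $\epsilon>0$ there is $N$ such that every sequence is $\epsilon$-shadowed with any prescribed gaps $s_i\ge N$.
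\end{definition}

No periodicity is required of $w$. Weak specification implies the approximate product property of Pfister and Sullivan, so their result \cite[Theorem 2.1]{ps} gives the following.

\begin{theorem}\label{thm:ps}
Suppose that $T$ has the weak specification property. For every invariant probability measure $\nu$ there are ergodic measures $\nu_j\to\nu$ with $\liminf_j h_{\nu_j}(T)\ge h_\nu(T)$.
\end{theorem}

\subsection{Homoclinic classes}
Let $f$ be a $C^\infty$ diffeomorphism of $M$ and let $\cO$ be a periodic orbit of saddle type. An ergodic measure with one positive and one negative Lyapunov exponent is \emph{homoclinically related} to $\cO$ if, for almost every $z$, the manifold $W^u(z)$ has a transverse intersection with $W^s(\cO)$, and $W^s(z)$ has a transverse intersection with $W^u(\cO)$. We say \emph{related} for short, and we use the same word for periodic orbits. The \emph{homoclinic class} $H(\cO)$ is the closure of the set of transverse intersections of $W^u(\cO)$ and $W^s(\cO)$. Neither notion changes if $\cO$ is replaced by a related orbit. A \emph{horseshoe} is a transitive, locally maximal hyperbolic Cantor set.

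\begin{theorem}[Katok \cite{ka}; Buzzi, Crovisier and Sarig {\cite[Theorem 1, Sections 2 and 4]{bcs1}}]\label{thm:bcs}
Let $H=H(\cO)$ be infinite.
\begin{enumerate}
\item Every ergodic measure related to $\cO$ is carried by $H$. Every ergodic measure in $\M_f(H)$ with positive entropy is related to $\cO$.
\item If $f$ is topologically transitive, then every ergodic measure with positive entropy is carried by $H$. If $f$ is topologically mixing, then $H$ has period one: for $p\in\cO$ and $n\in\Z$, the manifold $f^n(W^u(p))$ has a transverse intersection with $W^s(p)$.
\item Let $K$ be a horseshoe. If a compact $C^\infty$ curve meets $W^s_\loc(z)$ for every $z$ in a non-empty open subset of $K$, then one of these intersections is transverse.
\end{enumerate}
\end{theorem}

Part (c) is a consequence of the Sard theorem of \cite[Section 4]{bcs1}. The leaves tangent to the curve have transverse Hausdorff dimension zero, whereas every open piece of the stable lamination of $K$ has positive transverse dimension.

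\subsection{Codings}
Let $(\Sigma,\sigma)$ be a two-sided transitive countable Markov shift. We assume that it is locally compact, that is, each symbol has finitely many successors and predecessors. Let $\Sigma^\#$ be the set of sequences in which some symbol appears infinitely often in the future and some symbol appears infinitely often in the past. For an admissible word $w=w_0\dots w_L$ we write $[w]=\{\omega\in\Sigma:\omega_i=w_i\text{ for }0\le i\le L\}$.

A \emph{coding} of $H$ is a H\"older map $\Pi:\Sigma\to H$, defined on such a shift, which satisfies $\Pi\circ\sigma=f\circ\Pi$ and is finite-to-one on $\Sigma^\#$. A coding preserves the entropy of every invariant probability measure. Hence an invariant lift $\bar\mu$ of $\mu$ is a measure of maximal entropy of $\Sigma$. By Gurevich's theorem \cite{gu}, there are then positive numbers $l_v,r_v$, indexed by the symbols, such that
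\begin{equation}\label{eq:parry}
\bar\mu[w_0\dots w_L]=l_{w_0}r_{w_L}e^{-hL}.
\end{equation}

\begin{theorem}[Buzzi, Crovisier and Sarig]\label{thm:coding}
Let $H=H(\cO)$ be an infinite homoclinic class of a $C^\infty$ surface diffeomorphism.
\begin{enumerate}
\item Any finite family of ergodic measures related to $\cO$ lifts to a single coding of $H$ \cite[Theorem 3.5]{bcs1}.
\item The measure $\mu$ lifts to a coding of $H$ by an SPR shift \cite{bcs2}. In particular, for each symbol $v$ of this shift there are $C_0,c>0$ such that
\begin{equation}\label{eq:spr}
\bar\mu\{\omega:\omega_i\ne v\text{ for }0\le i<m\}\le C_0e^{-cm}\quad\text{for all }m\ge1 .
\end{equation}
\end{enumerate}
\end{theorem}

We also use the following special case of the pressure density theorem of Iommi, Jordan and Velozo \cite[Theorem 2.3]{ijv}. It is stated there for one-sided shifts, and it passes to natural extensions.

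\begin{lemma}\label{lem:ijv}
Let $\bar\nu$ be an invariant probability measure on a transitive countable Markov shift of finite entropy. There are ergodic measures $\bar\nu_j$ with compact support such that $\bar\nu_j\to\bar\nu$ in the weak$^*$ topology and $h_{\bar\nu_j}(\sigma)\to h_{\bar\nu}(\sigma)$.
\end{lemma}

\section{The factor and specification}\label{sec:factor}

In this section we construct $\pi$ and prove Theorem~\ref{thm:spec}(a). We collapse the continua that never stretch across a fixed square centred at a saddle. By compactness, a continuum that has definite size in the quotient stretches across the square in bounded time, and this is the source of specification. Apart from one use of Theorem~\ref{thm:bcs}(b) in the mixing case, the arguments only require $f$ to be $C^1$.

We use three classical facts (see \cite{na} for background).
\begin{enumerate}[label={\upshape(T\arabic*)}]
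\item The continua in $M$ form a compact space for the Hausdorff metric.
\item If $C$ is a continuum, $\psi:C\to\R$ is continuous and $\psi(C)\supset[a,b]$, then some subcontinuum $C'\subset C$ satisfies $\psi(C')=[a,b]$.
\item In a closed square, every continuum joining the two vertical sides meets every continuum joining the two horizontal sides.
\end{enumerate}

\subsection{Crossings}
Since $H$ is infinite, it contains a horseshoe $K$ whose periodic orbits are related to $\cO$. All but finitely many periodic points of $K$ are accumulated by $K$ along each of their four local stable and unstable branches (see \cite[Appendix 2]{pt}). Fix such a point $p$. Each of its four branches contains a transverse intersection of $W^u(p)$ and $W^s(p)$. We may assume that $\cO$ is the orbit of $p$, and we write $W^s=W^s(\cO)$ and $W^u=W^u(\cO)$.

Let $k$ be twice the period of $p$ and let $g=f^k$. By the Hartman--Grobman theorem there are continuous coordinates $(x,y)\in[-4,4]^2$ centred at $p$ in which
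\[
g(x,y)=(2x,y/2)\quad\text{for }|x|\le2 .
\]
We take this chart so small that its axes lie in $W^u_\loc(p)$ and $W^s_\loc(p)$. Let $R=[-1,1]^2$. A \emph{horizontal crossing} is a continuum in $R$ that meets both sides $\{x=\pm1\}$. A \emph{vertical crossing} is a continuum in $R$ that meets both sides $\{y=\pm1\}$. Each statement below about horizontal crossings has a counterpart for vertical crossings and $f^{-1}$.

\begin{lemma}\label{lem:cross}
The following statements hold.
\begin{enumerate}
\item If $C$ is a horizontal crossing and $i\ge0$, then $g^i(C)$ contains a horizontal crossing lying in $\{|y|\le2^{-i}\}$.
\item Let $J\subset[-1,1]$ be a compact interval and let $n\ge0$. Suppose that $f^n(J\times\{0\})$ meets $W^s(p)$ transversally at an interior point. Then there are $r>0$ and $m\in n+k\N$ such that $f^m(C)$ contains a horizontal crossing for every continuum $C\subset[-1,1]\times[-r,r]$ with $x(C)\supset J$.
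\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use (T2) to find a subcontinuum $C'\subset C$ with $x(C')=[-2^{-i},2^{-i}]$, and apply $g^i$.

For (b), the inclination lemma gives $m\in n+k\N$ and a compact interval $J'\subset J$ such that $f^m(J'\times\{0\})$ lies in $(-3,3)\times(-1,1)$, with one endpoint in $\{x<-1\}$ and the other in $\{x>1\}$. If $r$ is small, then $f^m(J'\times[-r,r])$ also lies in $(-3,3)\times(-1,1)$, and the images of its two vertical sides lie in $\{x<-1\}$ and $\{x>1\}$. By (T2), $C$ has a subcontinuum $C'$ with $x(C')=J'$. A second application of (T2) gives a horizontal crossing in $f^m(C')$.
\end{proof}

\begin{definition}
A continuum $C\subset M$ is \emph{$u$-essential} if $f^n(C)$ contains a horizontal crossing for some $n\in\Z$, and \emph{$s$-essential} if $f^n(C)$ contains a vertical crossing for some $n\in\Z$. It is \emph{essential} if it has one of these properties, and \emph{null} otherwise.
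\end{definition}

Points are null, and so are subcontinua and iterates of null continua. We next show that being essential can be read from a single real function. Define a continuous map $\psi:M\to[0,1]$ by $\psi=\max(|x|,|y|)$ on $R$ and $\psi=1$ outside $R$.

By the choice of $p$, Lemma~\ref{lem:cross}(b) applies with $n=0$ to $J=[\frac14,1]$ and to $J=[-1,-\frac14]$, and so does its vertical counterpart. Fix a number $r_0<1$, an integer power of $2$, and $m_0\in k\N$ that work in all four cases. A common value of $m_0$ exists by Lemma~\ref{lem:cross}(a).

\begin{lemma}\label{lem:annulus}
Let $C$ be a continuum.
\begin{enumerate}
\item If $\psi(C)\supset[r/4,r]$ for some $r=2^{-i}\le r_0$, then either $f^{ik+m_0}(C)$ contains a horizontal crossing, or $f^{-ik-m_0}(C)$ contains a vertical crossing.
\item If $C$ is essential, then $\psi(f^nC)\supset[r_0/16,1]$ for some $n\in\Z$.
\end{enumerate}
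\end{lemma}

\begin{proof}
For (a), take a subcontinuum $C'$ with $\psi(C')=[r/4,r]$. It lies in $[-r,r]^2$ and it meets $[-r/4,r/4]^2$. It also meets a side of $[-r,r]^2$, say $\{x=r\}$; the other three cases are symmetric. Then $g^i(C')\subset[-1,1]\times[-r_0,r_0]$ and $x(g^iC')\supset[\frac14,1]$. The conclusion follows from the choice of $r_0$ and $m_0$.

For (b), suppose that an iterate of $C$ contains a horizontal crossing $C'$. Then $C'$ meets $\{x=0\}$, so $\min\psi(g^iC')\le2^{-i}$. By Lemma~\ref{lem:cross}(a) we have $\max\psi(g^iC')=1$. Since $\psi(g^iC')$ is an interval, it suffices to take $i$ large. The vertical case is symmetric.
\end{proof}

\subsection{Construction of the factor}
Write $z\sim w$ if some null continuum contains both $z$ and $w$.

\begin{proposition}\label{prop:quotient}
The relation $\sim$ is a closed $f$-invariant equivalence relation, and its classes are null continua.
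\end{proposition}

\begin{proof}
We first show that a Hausdorff limit of null continua is null. If $C$ is essential, choose $n$ as in Lemma~\ref{lem:annulus}(b). Every continuum $C'$ close to $C$ satisfies $\psi(f^nC')\supset[r_0/4,r_0]$, and so is essential by Lemma~\ref{lem:annulus}(a).

Next, let $C_1$ and $C_2$ be intersecting continua whose union is essential. For some $n$, the two closed intervals $\psi(f^nC_1)$ and $\psi(f^nC_2)$ cover $[r_0/16,r_0]$. One of them therefore contains $[r_0/16,r_0/4]$ or $[r_0/4,r_0]$, and the corresponding continuum is essential. Hence the union of two intersecting null continua is null.

The second property shows that $\sim$ is transitive. The first, together with (T1), shows that it is closed. Invariance is clear. Finally, let $(z_j)_j$ be a dense sequence in a class, and let $C_j$ be a null continuum containing $z_1$ and $z_j$. The null continua $C_1\cup\dots\cup C_j$ converge to the class, which is thus a null continuum.
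\end{proof}

Let $\hM=M/\!\sim$, let $\pi$ be the quotient map and let $\hf$ be the induced homeomorphism. Since the relation is closed, $\hM$ is compact and metrizable. Fix a metric $\widehat d$ on it, and for $z,w\in M$ and $C\subset M$ set
\[
\rho(z,w)=\widehat d(\pi z,\pi w),\qquad |C|=\sup_{z,w\in C}\rho(z,w).
\]
The size $|C|$ depends continuously on the continuum $C$, and $C$ is essential if and only if $|C|>0$.

\begin{lemma}\label{lem:touch}
A null continuum that meets $W^s$ is contained in $W^s$. The same holds for $W^u$.
\end{lemma}

\begin{proof}
After iterating, assume that the null continuum $C$ meets $W^s(p)$. Then $\min\psi(g^iC)\to0$ as $i\to\infty$. By Lemma~\ref{lem:annulus}(a), $g^i(C)\subset R$ for all large $i$. A point whose forward $g$-orbit stays in $R$ lies on $\{x=0\}$, so $C\subset W^s(p)$.
\end{proof}

\subsection{Specification}
An \emph{unstable arc} is a compact interval in one of the immersed lines $W^u(f^ip)$, and \emph{stable arcs} are defined in the same way. The backward iterates of an unstable arc have diameter tending to zero in $M$, while vertical crossings persist under $g^{-1}$. Hence an unstable arc is never $s$-essential. Likewise, a stable arc is never $u$-essential.

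\begin{lemma}\label{lem:grow}
For every $\epsilon>0$ there is $N=N(\epsilon)\ge k$ with the following properties.
\begin{enumerate}
\item If $D$ is an unstable arc with $|D|\ge\epsilon$ and $n\ge0$, then $f^{n+b}(D)$ contains a horizontal crossing for some $1\le b\le N$.
\item If $E$ is a stable arc with $|E|\ge\epsilon$ and $n\ge0$, then $f^{-n-a}(E)$ contains a vertical crossing for some $1\le a\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The continua with $|C|\ge\epsilon$ form a compact set of essential continua. By Lemma~\ref{lem:annulus}(b), each has a neighbourhood on which $\psi(f^jC')\supset[r_0/4,r_0]$ holds with a fixed $j$. Take a finite subcover and apply Lemma~\ref{lem:annulus}(a). We obtain $N_0$ such that, whenever $|C|\ge\epsilon$, some $f^i(C)$ with $|i|\le N_0$ contains a horizontal or a vertical crossing.

If $C$ is an unstable arc, this crossing must be horizontal. By Lemma~\ref{lem:cross}(a), $f^{i+jk}(C)$ then contains a horizontal crossing for every $j\ge0$. This proves (a) with $N=N_0+k$, and (b) is symmetric.
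\end{proof}

Each of the finitely many lines that make up $W^s$ and $W^u$ contains an essential arc. So there is $\epsilon_0>0$ such that every point of $W^s$ lies in a stable arc of size at least $\epsilon_0$, and every point of $W^u$ lies in an unstable arc of size at least $\epsilon_0$.

\begin{lemma}\label{lem:dense}
The sets $\pi(W^s)$ and $\pi(W^u)$ are dense in $\hM$.
\end{lemma}

\begin{proof}
Let $z\in M$ and $0<\epsilon<\epsilon_0$. There is a path $C$ starting at $z$ with $|C|=\epsilon$, and it is essential. If $C$ is $u$-essential it meets $W^s$, because horizontal crossings meet $\{x=0\}$. Otherwise $C$ is $s$-essential and meets $W^u$ at a point $w$. An unstable arc of size $\epsilon$ through $w$ is $u$-essential, so it meets $W^s$. In both cases $W^s$ contains a point at $\rho$-distance at most $2\epsilon$ from $z$. The argument for $W^u$ is symmetric.
\end{proof}

The next result is the inductive step. It says that every unstable crossing contains a piece that follows a prescribed orbit segment and then becomes a crossing again.

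\begin{proposition}\label{prop:step}
Let $0<\epsilon<\epsilon_0$ and $N=N(\epsilon)$. For every $z\in M$ and $n\ge0$ there is $1\le a\le N$ with the following property. For every unstable arc $D$ which is a horizontal crossing, there are a subarc $D'\subset D$ and $1\le b\le N$ such that $f^{a+n+b}(D')$ is a horizontal crossing and
\[
\rho(f^{a+i}w,f^iz)\le3\epsilon\quad\text{for all }w\in D'\text{ and }0\le i\le n .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dense} and the continuity of $\hf$, there is $z'\in W^s$ with $\rho(f^iz',f^iz)\le\epsilon$ for $0\le i\le n$. Enlarge $\{z'\}$ continuously to a stable arc of size at least $\epsilon_0$. At some stage we obtain a stable arc $E\ni z'$ with
\[
\max_{0\le i\le n}|f^iE|=\epsilon .
\]
Apply Lemma~\ref{lem:grow}(b) to an iterate of $E$ that realizes this maximum. We find $1\le a\le N$ such that $f^{-a}(E)$ contains a vertical crossing.

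Now let $D$ be given. By (T3) there is $w_0\in D$ with $f^aw_0\in E$. Thus $\rho(f^{a+i}w_0,f^iz)\le2\epsilon$ for $0\le i\le n$. Enlarging $\{w_0\}$ continuously to $D$, we obtain a subarc $D_1\ni w_0$ such that
\[
\max_{0\le i\le n}|f^{a+i}D_1|\le\epsilon ,
\]
and either equality holds or $D_1=D$. Every point of $D_1$ satisfies the required inequality. Moreover, $f^{a+n+b}(D_1)$ contains a horizontal crossing for some $1\le b\le N$. This follows from Lemma~\ref{lem:grow}(a) if equality holds, and from Lemma~\ref{lem:cross}(a) and $N\ge k$ if $D_1=D$. Let $D'$ be the preimage of that crossing. It is a subcontinuum of an arc, hence an arc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}(a)]
Let $(\pi z_i,n_i)_{i\ge1}$ be a sequence of orbit segments of $\hf$, and let $a_i$ be the integer that Proposition~\ref{prop:step} assigns to $(z_i,n_i)$. Apply the proposition to $(z_1,n_1)$ and $D=[-1,1]\times\{0\}$. Then apply it to $(z_2,n_2)$ and the crossing $f^{a_1+n_1+b_1}(D')$, and continue inductively. Pulling back the successive subarcs, we get a nested sequence of compact subarcs of $D$. If $w$ belongs to all of them, then $\pi(f^{a_1}w)$ $3\epsilon$-shadows the given sequence with gaps $b_i+a_{i+1}\le2N$. This proves weak specification.

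Suppose now that $f$ is topologically mixing. By Theorem~\ref{thm:bcs}(b), for each $0\le n<k$ the line $f^n(W^u(p))$ meets $W^s(p)$ transversally. After applying a negative power of $g$, the intersection point lies in $f^n((-1,1)\times\{0\})$. So Lemma~\ref{lem:cross}(b) applies with $J=[-1,1]$ in every residue class modulo $k$. Combining it with Lemma~\ref{lem:cross}(a), we find $N_1$ such that $f^m(C)$ contains a horizontal crossing for every horizontal crossing $C$ and every $m\ge N_1$.

Given gaps $s_i\ge2N+N_1$, repeat the construction above with one change. After the $i$-th step, iterate the crossing $s_i-b_i-a_{i+1}\ge N_1$ more times and pass to a horizontal crossing inside the image. This is possible because $a_{i+1}$ depends only on $(z_{i+1},n_{i+1})$. The resulting gaps are exactly $s_i$.
\end{proof}

\section{Invariant measures and entropy density}\label{sec:measures}

In this section we show that $\pi$ loses no entropy on $H$ and that every invariant measure of $\hf$ comes from $H$. Specification then yields approximations of arbitrary invariant measures by hyperbolic ones. From now on $f$ is $C^\infty$.

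\subsection{Fibres and entropy}

\begin{proposition}\label{prop:trivial}
If $\nu\in\M_f(H)$ is ergodic and $h_\nu(f)>0$, then $\nu(M_0)=1$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:bcs}(a), $\nu$ is related to $\cO$. Let $\Lambda$ be a compact Pesin block of measure close to one, on which the local stable and unstable manifolds have uniform size and vary continuously in the $C^1$ topology. By Katok's closing lemma \cite{ka}, the local manifolds of almost every point of $\Lambda$ are limits of local manifolds of periodic points related to $\cO$. By the inclination lemma they are therefore $C^1$ limits of arcs of $W^s$ and $W^u$, respectively. Shrinking $\Lambda$ slightly, we assume that this holds at each of its points.

Since $h_\nu(f)>0$, the conditional measures of $\nu$ on stable and unstable manifolds have no atoms \cite{ly}. A subset of a line has only countably many points that are isolated from one side. Hence almost every $z\in\Lambda$ is accumulated by $\Lambda$ from both sides in $W^u_\loc(z)$, and from both sides in $W^s_\loc(z)$. Almost every $z$ also lies outside $W^s\cup W^u$. Fix a point $z$ with these properties.

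Take $C^1$ coordinates $(s,t)$ centred at $z$ in which $W^u_\loc(z)$ is the horizontal axis and $W^s_\loc(z)$ is the vertical axis. Let $r>0$ be small. Choose two points of $\Lambda\cap W^u_\loc(z)$ very close to $z$, one on each side. Their local stable manifolds contain graphs over $|t|\le r$ that are close to the vertical axis. These graphs do not meet the axis, because stable manifolds do not branch. Approximating them by arcs of $W^s$, we get two graphs $s=\alpha_\pm(t)$ over $|t|\le r$, contained in $W^s$, with $0<\pm\alpha_\pm<r$. In the same way we get two graphs $t=\beta_\pm(s)$ over $|s|\le r$, contained in $W^u$, with $0<\pm\beta_\pm<r$. The set
\[
V=\{(s,t)\in(-r,r)^2:\alpha_-(t)<s<\alpha_+(t),\ \beta_-(s)<t<\beta_+(s)\}
\]
is an open neighbourhood of $z$ whose boundary lies in $W^s\cup W^u$.

By Lemma~\ref{lem:touch}, the fibre of $z$ does not meet $W^s\cup W^u$. Being connected, it is contained in $V$. Since $r$ is arbitrary, $z\in M_0$.
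\end{proof}

For the next proof, note that $W^s_\loc(z)$ is close to $W^s_\loc(p)$ when $z\in K$ is close to $p$, and so contains a vertical crossing. By (T3), there is a neighbourhood $K'$ of $p$ in $K$ such that
\begin{equation}\label{eq:meets}
\text{every horizontal crossing meets $W^s_\loc(z)$ for every $z\in K'$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:spec}(b) and (c)]
Let $U\subset\hM$ be open and non-empty. By Lemma~\ref{lem:dense}, $\pi^{-1}(U)$ contains an unstable arc $D$ with $|D|>0$. Some iterate $f^n(D)$ contains a horizontal crossing. By \eqref{eq:meets} and Theorem~\ref{thm:bcs}(c), the $C^\infty$ curve $f^n(D)$ meets a stable leaf of $K$ transversally. That leaf is a $C^1$ limit of arcs of $W^s$, so the intersection point is a limit of transverse homoclinic points of $\cO$. Thus $D$ meets $H$. This shows that the compact set $\pi(H)$ is dense, so $\pi(H)=\hM$.

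By Proposition~\ref{prop:trivial}, $\pi$ is a measurable isomorphism for each ergodic $\nu\in\M_f(H)$ of positive entropy. Hence $h_{\pi_*\nu}(\hf)=h_\nu(f)$ for these measures. The equality is obvious when $h_\nu(f)=0$, and it extends to $\M_f(H)$ by ergodic decomposition. This proves (b).

Assume that $f$ is topologically transitive. By Theorem~\ref{thm:bcs}(b), $\pi$ preserves the entropy of every $f$-invariant probability measure on $M$. The conditional variational principle \cite{lw,ds} states that
\[
\sup_{\widehat z\in\hM}h(f,\pi^{-1}(\widehat z))=\sup_\nu\big(h_\nu(f)-h_{\pi_*\nu}(\hf)\big),
\]
where $\nu$ runs over these measures. So all fibres have zero entropy for $f$, and likewise for $f^{-1}$.

Conversely, a continuum that is not contained in a fibre is essential. If it is $u$-essential, then by \eqref{eq:meets} one of its iterates meets $W^s_\loc(z)$ for every $z\in K'$. These leaves are uniformly contracted, so the entropy of the continuum is at least $h(f,K')=h_{\rm top}(f|_K)>0$. If it is $s$-essential, the same holds for $f^{-1}$. This proves (c).
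\end{proof}

\subsection{Entropy density}
The next result applies to all invariant measures, including those that lift to no coding.

\begin{theorem}\label{thm:density}
Let $\hnu$ be an $\hf$-invariant probability measure. There are ergodic measures $\nu_j$ of positive entropy, related to $\cO$, such that
\[
\pi_*\nu_j\to\hnu\quad\text{and}\quad\liminf_{j\to\infty}h_{\nu_j}(f)\ge h_{\hnu}(\hf).
\]
If $\hnu=\pi_*\nu$ and $\nu(M_0)=1$, then $\nu_j\to\nu$.
\end{theorem}

\begin{proof}
For $0<t<1$ the measure $(1-t)\hnu+t\pi_*\mu$ has entropy $(1-t)h_{\hnu}(\hf)+th>0$. Apply Theorem~\ref{thm:ps} to these measures, which is allowed by Theorem~\ref{thm:spec}(a), and let $t\to0$. A diagonal choice gives ergodic measures $\hnu_j\to\hnu$ of positive entropy with $\liminf_jh_{\hnu_j}(\hf)\ge h_{\hnu}(\hf)$.

Since $\pi(H)=\hM$, each $\hnu_j$ has an ergodic lift $\nu_j\in\M_f(H)$. It has the same entropy as $\hnu_j$, so it is related to $\cO$ by Theorem~\ref{thm:bcs}(a).

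If $\nu(M_0)=1$, then $\nu$ is the only probability measure on $M$ that projects to $\pi_*\nu$. Every limit point of $(\nu_j)_j$ is therefore equal to $\nu$.
\end{proof}

\section{Rate functions}\label{sec:rate}

In this section we express the rate functions in terms of pressure and relate them to each other. The arguments are standard consequences of the upper semicontinuity of the entropy.

\begin{lemma}\label{lem:rate}
The functions $I$ and $\hI$ are lower semicontinuous. Moreover,
\[
I(\nu)=\sup_{\varphi\in C(H)}\Big(\int\varphi\dd\nu-P(\varphi)+h\Big)\quad\text{for }\nu\in\cP(H),
\]
and $\hI(\hnu)=\min\{I(\nu):\pi_*\nu=\hnu\}$ for $\hnu\in\cP(\hM)$.
\end{lemma}

\begin{proof}
The function $I$ is lower semicontinuous by Theorem~\ref{thm:tail}. For invariant $\nu$ the first formula is \cite[Theorem 9.12]{w}. If $\nu$ is not invariant, the supremum is infinite, since every coboundary has pressure $h$. The second formula holds because $\pi_*$ maps $\M_f(H)$ onto the set of $\hf$-invariant probability measures and preserves entropy. It implies that the sublevel sets of $\hI$ are compact.
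\end{proof}

\begin{lemma}\label{lem:J}
Let $\varphi$ be continuous and let $\gamma<\beta(\varphi)$. The minimizers in \eqref{eq:J} form a non-empty compact interval, and
\[
J^\varphi(\gamma)=-\min\Big\{I(\nu):\int\varphi\dd\nu\ge\gamma\Big\}.
\]
For each minimizer $q_0$, the minimum on the right is attained at an equilibrium state of $q_0\varphi$ on $H$.
\end{lemma}

\begin{proof}
The convex function $q\mapsto P(q\varphi)-q\gamma$ is at least $q(\beta(\varphi)-\gamma)$, which gives the first assertion. If $\nu\in\M_f(H)$ and $\int\varphi\dd\nu\ge\gamma$, then $P(q\varphi)-q\gamma\ge h_\nu(f)$ for all $q\ge0$. Hence $J^\varphi(\gamma)\ge-I(\nu)$.

Since the entropy is upper semicontinuous, the subgradients of $q\mapsto P(q\varphi)$ at $q_0$ are exactly the integrals of $\varphi$ against equilibrium states of $q_0\varphi$. If $q_0$ is a minimizer, there is thus an equilibrium state $\nu$ with $\int\varphi\dd\nu\ge\gamma$, and with equality when $q_0>0$. It satisfies $h_\nu(f)=P(q_0\varphi)-q_0\gamma$, that is, $-I(\nu)=J^\varphi(\gamma)$.
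\end{proof}

\section{Large Deviations}\label{sec:ldp}

In this section we prove Theorem~\ref{thm:ldp}. The upper bounds follow from an estimate for the measure of Bowen balls that is uniform over the whole surface. The lower bounds are first proved for measures that lift to a coding, and then extended by entropy density.

\subsection{Proof of the upper bounds}
Fix an SPR coding $\Pi:\Sigma\to H$ as in Theorem~\ref{thm:coding}(b), and fix a symbol $v$. A \emph{loop of length} $L\ge1$ is an admissible word $w=w_0\dots w_L$ with $w_0=w_L=v$. By \eqref{eq:parry},
\begin{equation}\label{eq:loop}
\bar\mu[w]=\bar\mu[v]e^{-hL}\le e^{-hL}.
\end{equation}
We first show that few loops can follow the same orbit segment in $M$.

\begin{lemma}\label{lem:count}
For every $\theta>0$ there are $\epsilon>0$ and $C_1>0$ with the following property. Let $\cW$ be a set of loops of length $L$. Suppose that there are points $z_w\in\Pi[w]$ such that $d(f^iz_w,f^iz_{w'})\le2\epsilon$ for all $w,w'\in\cW$ and $0\le i<L$. Then $\#\cW\le C_1e^{\theta L}$.
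\end{lemma}

\begin{proof}
By Theorem~\ref{thm:tail} we can choose $\epsilon$ with $h^*(4\epsilon)\le\theta$. Choose $r\ge1$ such that $d(\Pi\omega,\Pi\omega')\le\epsilon$ whenever $\omega_i=\omega'_i$ for $|i|\le r$. By local compactness there are finitely many loops of each length, so we may assume that $L\ge2r$. For the same reason, the subwords $w_0\dots w_{2r}$ and $w_{L-2r}\dots w_L$ of a loop take a number of values that is bounded independently of $L$. It therefore suffices to prove that $\#\cW\le e^{\theta L}$ when these two subwords are the same for all $w\in\cW$.

Let $\Omega$ be the set of sequences $\omega$ such that $\omega_{jL}\dots\omega_{(j+1)L}\in\cW$ for all $j\in\Z$. It is a compact subset of $\Sigma^\#$, on which $\sigma^L$ is the full shift on $\#\cW$ symbols. We claim that
\[
d(f^i\Pi\omega,f^i\Pi\omega')\le4\epsilon\quad\text{for all }\omega,\omega'\in\Omega\text{ and }i\in\Z .
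\]
If $i$ is at distance less than $r$ from $L\Z$, then $\omega$ and $\omega'$ agree on $[i-r,i+r]$, and the claim holds. Otherwise $i=jL+i'$ with $r\le i'\le L-r$. Let $w$ and $w'$ be the $j$-th loops of $\omega$ and $\omega'$. The two points are within $\epsilon$ of $f^{i'}z_w$ and $f^{i'}z_{w'}$, respectively, and the claim follows.

Thus $Y=\Pi(\Omega)$ lies in a set $B_\infty(z,4\epsilon)$, and $h(f,Y)\le\theta$. Since $\Pi$ is finite-to-one on $\Omega$,
\[
\log\#\cW=h_{\rm top}(f^L|_Y)\le L\,h(f,Y)\le\theta L .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:gibbs}
For every $\eta>0$ there are $\epsilon>0$ and $C>0$ such that
\[
\mu\big(B_n(z,\epsilon)\big)\le Ce^{-n(h-\eta)}\quad\text{for all }z\in M\text{ and }n\ge1 .
\]
\end{proposition}

\begin{proof}
Let $c$ be as in \eqref{eq:spr} and fix an integer $A\ge h/c$. Given $\theta>0$, take $\epsilon$ and $C_1$ from Lemma~\ref{lem:count}. Since $h=h_{\rm top}(f|_H)$, there is $C_2$ such that, for every $m\ge0$, the set $H$ is covered by at most $C_2e^{(h+\theta)m}$ balls $B_m(\cdot,\epsilon)$. Fix such covers.

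By \eqref{eq:spr}, outside a set of $\bar\mu$-measure at most $2C_0e^{-hn}$, every sequence $\omega$ satisfies $\omega_{-s}=\omega_{n+t}=v$ for some $0\le s,t<An$. For each such pair put $L=s+n+t$. Let $\cW_{s,t}$ be the set of loops $w$ of length $L$ for which there is $z_w\in\Pi[w]$ with $f^sz_w\in B_n(z,\epsilon)$. By invariance and \eqref{eq:loop},
\begin{equation}\label{eq:sum}
\mu\big(B_n(z,\epsilon)\big)\le2C_0e^{-hn}+\sum_{0\le s,t<An}\#\cW_{s,t}\;e^{-h(s+n+t)} .
\end{equation}

Assign to each $w\in\cW_{s,t}$ a ball from the cover of order $s$ that contains $z_w$, and a ball from the cover of order $t$ that contains $f^{s+n}z_w$. The loops that receive the same pair of balls satisfy the hypothesis of Lemma~\ref{lem:count}. Hence
\[
\#\cW_{s,t}\le C_2^2e^{(h+\theta)(s+t)}\,C_1e^{\theta L}.
\]
Since $L\le(2A+1)n$, the sum in \eqref{eq:sum} is at most $C_1C_2^2(An)^2e^{-hn+2\theta(2A+1)n}$. The integer $A$ does not depend on $\theta$, so we conclude by choosing $\theta<\eta/(4A+2)$.
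\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:ldp}]
Let $\varphi\in C(H)$ and $\eta>0$. Take $\epsilon$ as in Proposition~\ref{prop:gibbs}, and decrease it so that $|\varphi(z)-\varphi(w)|\le\eta$ whenever $d(z,w)\le\epsilon$. If $Z_n$ is a maximal $(n,\epsilon)$-separated subset of $H$, then
\[
\int e^{S_n\varphi}\dd\mu\le Ce^{-n(h-2\eta)}\sum_{z\in Z_n}e^{S_n\varphi(z)} .
\]
Since $\eta$ is arbitrary, $\limsup_n\frac1n\log\int e^{S_n\varphi}\dd\mu\le P(\varphi)-h$.

Let $\cF$ be closed and let $\alpha<\inf_\cF I$. By Lemma~\ref{lem:rate}, the compact set $\cF\cap\cP(H)$ is covered by finitely many open sets of the form
\[
\cU_\varphi=\Big\{\nu\in\cP(H):\int\varphi\dd\nu>\alpha+P(\varphi)-h\Big\}.
\]
Markov's inequality gives $\limsup_n\frac1n\log\mu(\cE_n\in\cU_\varphi)\le-\alpha$ for each of them. Since $\cE_n\in\cP(H)$ almost surely, this proves part (b).

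The empirical measure of $\pi z$ is $\pi_*\cE_n(z)$. Applying (b) to preimages under $\pi_*$ of closed sets, and using Lemma~\ref{lem:rate}, we obtain the upper bound in part (a).
\end{proof}

\subsection{Proof of the lower bounds}
Let $\cL$ be the set of measures $\nu\in\M_f(H)$ such that
\[
\liminf_{n\to\infty}\frac1n\log\mu(\cE_n\in\cU)\ge-I(\nu)\quad\text{for every open set }\cU\ni\nu .
\]
Directly from this definition,
\begin{equation}\label{eq:closed}
\nu_j\in\cL,\quad\nu_j\to\nu,\quad\liminf_{j\to\infty}h_{\nu_j}(f)\ge h_\nu(f)\quad\Longrightarrow\quad\nu\in\cL .
\end{equation}

\begin{proposition}\label{prop:lower}
Every finite convex combination $\nu$ of ergodic measures related to $\cO$ belongs to $\cL$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:coding}(a) there is a coding $\Pi:\Sigma\to H$ to which both $\mu$ and $\nu$ lift. It need not be the coding used for the upper bounds. By Lemma~\ref{lem:ijv} and \eqref{eq:closed}, we may assume that $\nu=\Pi_*\bar\nu$, where $\bar\nu$ is ergodic and its support uses only a finite set $F$ of symbols.

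Let $\cU\ni\nu$ be open and let $\eta>0$. Choose $\delta>0$ and continuous functions $\varphi_1,\dots,\varphi_m$ such that $\cU$ contains every probability measure whose integrals of these functions are $2\delta$-close to those of $\nu$. By the Birkhoff and Shannon--McMillan--Breiman theorems, for large $n$ there are at least $e^{n(h_\nu(f)-\eta)}$ cylinders $[w_0\dots w_{n-1}]$, with symbols in $F$, that contain a point $\omega$ satisfying
\[
\Big|\frac1nS_n\varphi_i(\Pi\omega)-\int\varphi_i\dd\nu\Big|<\delta\quad\text{for }1\le i\le m .
\]
Each function $\varphi_i\circ\Pi$ is bounded and uniformly continuous, so its $n$-th Birkhoff sum varies by $o(n)$ on such a cylinder, uniformly in the cylinder. For large $n$, all these cylinders are therefore contained in $\Pi^{-1}\{\cE_n\in\cU\}$. By \eqref{eq:parry}, each has $\bar\mu$-measure at least $c_Fe^{-hn}$, where $c_F>0$ depends only on $F$. Hence
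\[
\mu(\cE_n\in\cU)\ge c_Fe^{-n(I(\nu)+\eta)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:ldp}]
We begin with part (a). Let $\widehat\cU\subset\cP(\hM)$ be open and let $\hnu\in\widehat\cU$ be invariant. Take $(\nu_j)_j$ as in Theorem~\ref{thm:density}. For large $j$ the open set $\pi_*^{-1}\widehat\cU$ contains $\nu_j$, and $\nu_j\in\cL$ by Proposition~\ref{prop:lower}. Therefore
\[
\liminf_{n\to\infty}\frac1n\log\mu\big(\pi_*\cE_n\in\widehat\cU\big)\ge\liminf_{j\to\infty}h_{\nu_j}(f)-h\ge-\hI(\hnu).
\]

For part (c) we must show that $\cG\subset\cL$. Let $\nu\in\cG$. Its entropy, and its integrals of continuous functions, are the averages of those of its ergodic components. Hence $\nu$ is a limit, with convergence of entropies, of finite convex combinations of ergodic measures that are related to $\cO$ or carried by $M_0$. By Theorem~\ref{thm:density}, each measure of the second kind is a limit of measures of the first kind, with no loss of entropy. Proposition~\ref{prop:lower} and \eqref{eq:closed} now give $\nu\in\cL$. This completes the proof of Theorem~\ref{thm:ldp}.
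\end{proof}

\subsection{Further consequences}

\begin{proof}[Proof of Corollary~\ref{cor:level1}]
The upper bound follows from Theorem~\ref{thm:ldp}(b) and Lemma~\ref{lem:J}, with no further assumption on $\varphi$.

For the lower bound, let $q_0$ be the largest minimizer in \eqref{eq:J}, and let $\nu$ be the equilibrium state of $q_0\varphi$ given by Lemma~\ref{lem:J}. Suppose that $\nu'\in\M_f(H)$ satisfies $\int\varphi\dd\nu'>\gamma$, and put $\nu_t=(1-t)\nu+t\nu'$. Then $\int\varphi\dd\nu_t>\gamma$ for $0<t<1$, and $-I(\nu_t)\to J^\varphi(\gamma)$ as $t\to0$. It remains to choose $\nu'$ so that a lower bound applies at $\nu_t$.

In case (a), $\varphi$ descends to a continuous function on $\hM$. We take any such $\nu'$ and apply Theorem~\ref{thm:ldp}(a) at $\pi_*\nu_t$.

In case (b), choose $q_1>q_0$ so close to $q_0$ that $P(q_1\varphi)>q_1\beta(\varphi)$, and let $\nu'$ be an equilibrium state of $q_1\varphi$. Since $q_0$ is the largest minimizer, $\int\varphi\dd\nu'>\gamma$. Almost every ergodic component of $\nu_t$ is an equilibrium state of $q\varphi$ for some $q\in\{q_0,q_1\}$, so its entropy is at least $P(q\varphi)-q\beta(\varphi)>0$. Thus $\nu_t\in\cG$, and Theorem~\ref{thm:ldp}(c) applies.
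\end{proof}

\section{Applications and Examples}\label{sec:ex}

\subsection{Periodic orbits and tight diffeomorphisms}
Katok \cite{ka} showed that every ergodic hyperbolic measure is a limit of measures on periodic orbits. Up to the factor $\pi$, neither ergodicity nor hyperbolicity is needed.

\begin{corollary}
Let $H(\cO)$ be an infinite homoclinic class of a $C^\infty$ surface diffeomorphism $f$, and let $\nu$ be any $f$-invariant probability measure. There are periodic orbits related to $\cO$ whose invariant probability measures $m_j$ satisfy $\pi_*m_j\to\pi_*\nu$. If $\nu(M_0)=1$, then $m_j\to\nu$.
\end{corollary}

\begin{proof}
Apply Katok's theorem to the measures given by Theorem~\ref{thm:density} for $\hnu=\pi_*\nu$.
\end{proof}

Following \cite{cp}, call $f$ \emph{tight} if every continuum with more than one point has positive entropy for $f$ or for $f^{-1}$. For these maps nothing has to be collapsed.

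\begin{corollary}
Let $f$ be a topologically transitive and tight $C^\infty$ surface diffeomorphism. Its measure of maximal entropy satisfies the level-2 large deviation principle on $M$, with rate function $h_{\rm top}(f)-h_\nu(f)$ on invariant measures and $\infty$ elsewhere. If $f$ is topologically mixing, then it has the specification property.
\end{corollary}

\begin{proof}
A tight diffeomorphism has positive entropy, and so it has an infinite homoclinic class $H$. By parts (c) and (b) of Theorem~\ref{thm:spec}, $\pi$ is a homeomorphism and $H=M$. Now apply Theorems~\ref{thm:ldp}(a) and~\ref{thm:spec}(a).
\end{proof}

\subsection{A diffeomorphism with no large deviation principle}
We blow up a neutral fixed point of a horseshoe. This is done in such a way that the fraction of a long excursion spent in a given region oscillates with the length of the excursion.

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
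\emph{The horseshoe.} For large $t$ put
\[
\xi(t)=8\sin(\log\log t),\qquad\alpha_1(t)=\frac1{\log t},\qquad\alpha_2(t)=\frac1{\log t+\xi(t)} .
\]
Note that $\xi(\tau t)-\xi(t)\to0$ as $t\to\infty$, uniformly for $\tau$ in a compact subset of $(0,\infty)$. Both functions $\alpha_i$ are decreasing and convex for large $t$. The vector fields $\alpha_i'\circ\alpha_i^{-1}$, and all their derivatives, are bounded by $e^{-1/x}$ times a power of $1/x$ as $x\to0^+$. So their odd extensions are $C^\infty$ and flat at $0$.

Extending their time-one maps, we get increasing $C^\infty$ diffeomorphisms $G_1,G_2$ defined near $[0,1]$ such that
\[
G_i([0,1])=[0,\tfrac13],\qquad G_i'(0)=1,\qquad G_i'(x)<1\ \text{ for }x\ne0,
\]
and $G_i(\alpha_i(t))=\alpha_i(t+1)$ for large $t$. Define
\[
F(x,y)=\begin{cases}(G_1^{-1}(x),G_2(y))&\text{near }[0,\frac13]\times[0,1],\\[2pt] (3-3x,\,1-y/3)&\text{near }[\frac23,1]\times[0,1].\end{cases}
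\]
As in Smale's construction, $F$ extends to a $C^\infty$ diffeomorphism of the sphere whose non-wandering set consists of a sink, a source and the maximal invariant set $\Lambda$ of the two strips. Label the left strip $0$ and the right strip $1$. The maps $G_i$ strictly decrease distances, so itineraries conjugate $F|_\Lambda$ to the full shift on two symbols.

Consider a maximal block of $L$ zeros in an itinerary, and let $(x_j,y_j)_{0\le j<L}$ be the corresponding points of the orbit. Then $x_j\in G_1^{L-j}([\frac23,1])$ and $y_j\in G_2^j([\frac23,1])$. Thus $x_j=\alpha_1(L-j+O(1))$ and $y_j=\alpha_2(j+O(1))$ when $j$ and $L-j$ are large. The function $u=1/x-1/y$ therefore satisfies
\begin{equation}\label{eq:u}
u(x_j,y_j)=\log\frac{L-j}{j}-\xi(L)+o(1)\quad\text{as }L\to\infty,
\end{equation}
uniformly for $j/L$ in a compact subset of $(0,1)$.

\emph{The blow-up.} Since $DF(0)$ is the identity, the lift of $F$ to the real blow-up of the origin fixes the exceptional circle pointwise. Blow up once more, at the point of this circle given by the direction $y=x$. We obtain a $C^\infty$ diffeomorphism $f$ of a closed surface. The two exceptional circles are invariant and carry no entropy. So $f$ has a unique measure of maximal entropy $\mu$, under which the symbols of the itinerary are independent and uniform.

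The second blow-up has a chart $(x,v)$ in which $y=x+x^2v$, and there $u=v/(1+xv)$. Hence $(x,u)$ are smooth coordinates on the region $\{|x|<\frac12,\ |u|<1\}$. Let
\[
\varphi=\chi_1(u)\chi_2(x),
\]
where $\chi_1,\chi_2$ are $C^\infty$ functions with values in $[0,1]$. We take $\chi_1$ equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. We take $\chi_2$ equal to $1$ near $0$ and with small support.

If $\tau$ is uniform in $(0,1)$, then $\log\frac{1-\tau}\tau$ has density at most $\min(\frac14,e^{-|s|})$ at $s\in\R$. By \eqref{eq:u}, for every maximal block of sufficiently large length $L$,
\begin{equation}\label{eq:block}
\sum_{j=0}^{L-1}\varphi(x_j,y_j)\le\frac L3,\qquad\text{and}\qquad\sum_{j=0}^{L-1}\varphi(x_j,y_j)\le\frac L{1000}\quad\text{if }\xi(L)\ge\frac{15}2 .
\end{equation}
Here we used that $e^{-7}<10^{-3}$. The threshold on $L$ does not depend on $\chi_2$. We choose the support of $\chi_2$ so small that $\varphi$ vanishes along all shorter blocks and on the right strip. Then \eqref{eq:block} holds for every $L$.

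\emph{Two different rates.} First let $n\to\infty$ along a sequence with $\xi(n)\to0$. Consider the itineraries in which the times $-10n,\dots,10n-1$ form a maximal block of zeros. The times $0,\dots,n-1$ correspond to $j/L\in[\frac12,\frac{11}{20}]$, and $\log\frac{11}9<\frac14$. By \eqref{eq:u}, $\varphi=1$ at all these times when $n$ is large. Hence
\begin{equation}\label{eq:often}
\mu(S_n\varphi\ge n)\ge2^{-20n-2}.
\end{equation}

Now let $n\to\infty$ along a sequence with $\xi(n)\to8$, and suppose that $S_n\varphi>\frac34n$. By \eqref{eq:block}, the maximal blocks contained in $\{0,\dots,n-1\}$ contribute at most $n/3$ in total. So a maximal block containing $0$ or $n-1$ contributes more than $n/5$, and its length $L$ exceeds $n/5$. If $L\le100n$ and $n$ is large, then $\xi(L)\ge\frac{15}2$, and \eqref{eq:block} bounds this contribution by $n/10$. Therefore $L>100n$, and there are $50n$ consecutive zeros immediately before or after one of the times $0$ and $n-1$. Hence
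\begin{equation}\label{eq:rare}
\mu\big(S_n\varphi>\tfrac34n\big)\le4\cdot2^{-50n}.
\end{equation}

The closed set $[1,\infty)$ is contained in the open set $(\frac34,\infty)$. So a large deviation principle for $\frac1nS_n\varphi$, with any rate function, would imply
\[
\limsup_{n\to\infty}\frac1n\log\mu(S_n\varphi\ge n)\le\liminf_{n\to\infty}\frac1n\log\mu\big(S_n\varphi>\tfrac34n\big).
\]
By \eqref{eq:often} the left side is at least $-20\log2$, and by \eqref{eq:rare} the right side is at most $-50\log2$. This contradiction completes the proof.
\end{proof}

\end{document}
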